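\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Car}{{\mathsf C}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\uk}{{\mathbf k}}
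\newcommand{\uD}{{\mathbf D}}
\newcommand{\uF}{{\mathbf F}}
\newcommand{\uG}{{\mathbf G}}
\newcommand{\uK}{{\mathbf K}}
\newcommand{\uV}{{\mathbf V}}
\newcommand{\uO}{{\boldsymbol\Omega}}
\newcommand{\hG}{{\widehat G}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\title[Boundedness of Fano varieties of small complexity]{Boundedness of Fano varieties of small complexity in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The Borisov--Alexeev--Borisov conjecture predicts that $\epsilon$-lc Fano varieties of a given dimension form a bounded family. Birkar \cite{Bir19,Bir21} proved it in characteristic zero, using resolution of singularities, vanishing theorems and the Minimal Model Program. In an arbitrary characteristic $p$, the main known cases are still surfaces \cite{Ale94} and toric varieties \cite{BB}.

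We prove the conjecture in every characteristic and every dimension for varieties on which a reductive group acts with complexity at most one (Theorem~\ref{thm:main}). This class contains all spherical varieties, whose boundedness in characteristic zero is the theorem of Alexeev and Brion \cite{AB}. The proof follows neither \cite{AB} nor \cite{Bir21}, and most of it makes no use of the group. It shows that any sequence of $\epsilon$-lc Fano varieties violating the expected numerical bounds produces a non-Abhyankar valuation compatible with the Cartier operator.

In Section~\ref{sec:three}, we exclude such valuations for threefolds, with no symmetry assumption. Thus $\epsilon$-lc Fano threefolds have bounded degree and are birationally bounded in every characteristic, including $2$, $3$ and $5$. We do not prove the full conjecture; Remark~\ref{rem:left} says what is missing.

\section{Boundedness conjectures in characteristic $p$}

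We work over an algebraically closed field $k$ of characteristic $p>0$. A \emph{Fano variety} is a normal projective variety $X$ with $-K_X$ ample and $\bQ$-Cartier. If $\pi:X'\to X$ is birational with $X'$ normal, the \emph{log discrepancy} $a(E)$ of a prime divisor $E\subset X'$ is one plus its coefficient in $K_{X'}-\pi^*K_X$.

\begin{definition}
Let $0<\epsilon\le1$. We call $X$ \emph{$\epsilon$-lc} if $a(E)\ge\epsilon$ for all such $E$. We do not assume that $X$ has a resolution.
\end{definition}

\begin{conjecture}[BAB]\label{conj:BAB}
The $n$-dimensional $\epsilon$-lc Fano varieties are bounded, i.e.\ they occur among the fibers of one projective morphism of schemes of finite type over $k$.
\end{conjecture}

In positive characteristic, boundedness has been established:
\begin{enumerate}
\item for surfaces \cite{Ale94} and for toric varieties \cite{BB},
\item for homogeneous varieties \cite{Mac},
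\item for threefolds when $p$ is sufficiently large, by J.~Liu and X.~Jiang, see \cite{Jia},
\item for varieties whose global $F$-signature is bounded below \cite{Luo}.
\end{enumerate}

The following consequence of Conjecture~\ref{conj:BAB} implies birational boundedness.

\begin{conjecture}[Weak BAB]\label{conj:weak}
There is a positive integer $d=d(n,\epsilon,p)$ such that, for every $n$-dimensional $\epsilon$-lc Fano variety, $(-K_X)^n\le d$ and $|{-dK_X}|$ defines a birational map.
\end{conjecture}

For threefolds with $p>5$, a related volume bound is in \cite{Das}.

\begin{remark}
The proof in \cite{AB} uses two facts about spherical varieties. A reductive group has finitely many classes of self-normalizing spherical subgroups, and the colors have positive coefficients in $-K_X$. Both fail in characteristic $p$. For the first, see \cite[\S2]{Kno14}. For the second, let $\SL_2$ act on $\bP^1\times\bP^1$, with the action on the second factor twisted by the $q$-th power Frobenius. The closed orbit $D$ is the graph of Frobenius, the colors $D_1,D_2$ are two rulings, and $-K=D+(2-q)D_1+D_2$.
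\end{remark}

\section{Recall of the Cartier operator}

Let $X$ be an $n$-dimensional $\epsilon$-lc Fano variety, and put $N=n+1$. Write $K_X=\operatorname{div}\omega$ for a rational top form $\omega$. We will use:
\begin{enumerate}
\item the ring $R=\bigoplus_{d\ge0}R_d$, where $R_d=H^0(X,-dK_X)\tau^d$, and its fraction field $K=k(X)(\tau)$;
\item the normal cone $Y=\Spec R$ and the form $\theta=\omega\wedge d\tau$, which has no zeroes or poles on $Y$ and is invariant under $\operatorname{Aut}X$;
\item the map $\varphi:K\to K$ given by $\Car(f\theta)=\varphi(f)\theta$, where $\Car$ is the Cartier operator on top forms \cite[\S1.3]{BK}.
\end{enumerate}
The map $\varphi$ is additive, $\varphi(f^pg)=f\varphi(g)$, and $\varphi(R_d)\subseteq R_{(d+1)/p-1}$, the latter being zero for a non-integral index. It extends to $R_\Omega=R\otimes_k\Omega$ for any perfect field $\Omega\supseteq k$, and preserves all localizations of this ring.

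A \emph{divisorial valuation} is a positive integral multiple $w=b\ord_D$ of the order along a prime divisor on a normal model. Put $A(w)=b(1+\ord_D\theta)\in\bZ$. Suppose that $w$ is centered on a regular variety with a simple normal crossing divisor, and $\theta=u\theta_0$ where $\theta_0$ generates the logarithmic top forms. Then $A(w)-w(u)$ is the log discrepancy of $w$ for this pair. It is nonnegative, and it vanishes for monomial valuations. Since $\Car$ preserves logarithmic forms,
\begin{equation}\label{eq:CA}
w(\varphi f)+A(w)\ge\big(w(f)+A(w)\big)/p .
\end{equation}
For a set $S$ of functions, $w(S)$ denotes the infimum of $w$ on $S$.

\begin{lemma}\label{lem:elc}
Let $w$ be a divisorial valuation of $K$ with $A(w)\le0$ and $w(R_d)\ge-\delta d$ for all $d$. Then $\delta\ge\epsilon$.
\end{lemma}
\begin{proof}
Suppose $\delta<\epsilon$. If $w$ is trivial on $k(X)$, then $w(\tau)>-1$. So $w$ is centered on $\Spec k(X)[\tau]$, where $\theta$ is regular, and $A(w)>0$.

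Otherwise $w$ restricts to $b\ord_E$ with $b\ge1$. Let $e$ be the coefficient of $E$ in $\pi^*K_X$. For sufficiently divisible $d$, some $f\tau^d\in R_d$ has $\ord_Ef=de$. Hence $be+w(\tau)\ge-\delta$. Since $1+\ord_E\omega=e+a(E)$ and $\dlog\tau$ is logarithmic, we get $A(w)\ge b(e+a(E))+w(\tau)\ge\epsilon-\delta>0$.
\end{proof}

\begin{notation}
Let $m=m(X)$ be the least integer such that $R_{\le m}$ contains a $p$-basis $z_1,\dots,z_N$ of $K$. For real $j\ge0$ put
$$V_j=R_{\le jm},\qquad V=V_{2N}.$$
Then $\varphi(V_j)\subseteq V_{j/p}$, and $dz_1\wedge\dots\wedge dz_N=c\,\theta$ with $0\ne c\in V_N$. Let $Y^\circ=\Spec R[1/c]$. The letter $q=p^e$ always denotes a power of $p$, and $\fa^{[q]}$ is the Frobenius power of an ideal $\fa$.
\end{notation}

Expanding $g/c$ in the basis of monomials $z^a$, $a\in\{0,\dots,q-1\}^N$, of $K$ over $K^q$ gives
\begin{equation}\label{eq:root}
c^{q-1}g=\sum_a z^ag_a^q,\qquad g_a=\varphi^e(z^{q-1-a}g).
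\end{equation}
Here $z^{q-1}=(z_1\cdots z_N)^{q-1}$. We call the $g_a$ the \emph{$q$-roots} of $g$; compare \cite{BMS}.

\begin{lemma}\label{lem:roots}
\begin{enumerate}
\item The $q$-roots of an element of $V_{jq}$ lie in $V_{j+N}$. In particular, the $q$-roots of elements of $V_{Nq}$, or of $V$, lie in $V$.
\item $R[1/c]=k[V][1/c]$, and $z:Y^\circ\to\bA^N$ is \'etale.
\item Let $\fa$ be an ideal in a localization of $R_\Omega[1/c]$. Then $g\in\fa^{[q]}$ if and only if all $q$-roots of $g$ lie in $\fa$.
\item $(-K_X)^n\le N!\dim V$, and $|{-dK_X}|$ is birational for some $d$ depending only on $n$ and $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (3) are immediate from (\ref{eq:root}). Taking $q$ large gives the first claim of (2). For $q=p$, the formula reads $g/c=\sum z^a(g_a/c)^p$. So the $dz_l$ generate the differentials on $Y^\circ$, which gives the second claim.

By (1), $\dim V_{Nq}\le q^N\dim V$, and letting $q\to\infty$ bounds the degree. By (2), $K$ is generated by homogeneous elements $g$ of degree at most $2Nm$. Their degrees have greatest common divisor one, so some ratio $\tau'$ of monomials of bounded degree in them has degree one. The functions $g/\tau'^{\deg g}$ generate $k(X)$ and have a common denominator of bounded degree.
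\end{proof}

So Conjecture~\ref{conj:weak} follows from bounds on $m$ and $\dim V$.

\section{Boundedness of fibers of the anticanonical cone}\label{sec:fib}

Fix a sequence $X_i$ of $n$-dimensional $\epsilon$-lc Fano varieties, and a nonprincipal ultrafilter on the indices. The words \emph{almost all}, \emph{bounded} and \emph{limit} refer to this ultrafilter. We usually omit the index $i$, and statements about the individual $X_i$ are meant for almost all $i$. Unless we say otherwise, the numbers $j$, $q$, $C$ do not depend on $i$. Bold letters $\uk,\uK,\uV_j,\dots$ denote ultraproducts.

A scheme of finite type over an ultraproduct of fields is given by finitely many equations, so it has a \emph{specialization} over almost every factor. Its dimension, integrality, geometric irreducible components and normality agree with those of almost all specializations, see \cite{DS,Sch}.

In characteristic zero, sections with high multiplicity at a general point cut out the fibers of a fibration. This is proved by differentiation \cite{EKL,HK}. We use $q$-roots instead.

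For a point $y$ of $Y^\circ$ with values in a universal domain, let $Y_q(y)\subseteq Y^\circ$ be the subscheme cut out by the linear combinations of elements of $V$ that lie in $\fm_y^{[q]}$. It contains $y$, is defined over $k(y)$, and grows with $q$. If $y'\in Y_q(y)$, then Lemma~\ref{lem:roots}(1),(3) give $V\cap\fm_y^{[qq']}\subseteq\fm_{y'}^{[q']}$. Thus
\begin{equation}\label{eq:trans}
y'\in Y_q(y)\quad\Longrightarrow\quad Y_{q'}(y')\subseteq Y_{qq'}(y).
\end{equation}

Let $\Omega$ be an algebraic closure of $K$, and $x\in Y^\circ(\Omega)$ the tautological generic point. The limit of $\dim_xY_q(x)$ is nondecreasing in $q$, so it equals a constant $t\le N$ for $q\ge q_0$. If $m$ is bounded, we choose $q_0>2Nm$.

\begin{lemma}\label{lem:fib}
Exactly one geometric irreducible component $\Gamma$ of $Y_{q_0}(x)$ contains $x$. It is the locus of $x$ over a subfield $F$ which is algebraically closed in $K$, with $\trdeg K/F=t$. The field $F$ is stable under the graded automorphisms of $R$. If $m$ is bounded, then $F\subseteq k(X)$.
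\end{lemma}
\begin{proof}
Let $\Gamma\ni x$ be a $t$-dimensional component, and $y$ a generic point of $\Gamma$ over $\Omega$. Let $\Gamma'\ni y$ be a component of $Y_{q_0}(y)$. The smallest closed set which is defined over $\Omega$ and contains $\Gamma'$ is irreducible. It contains $\Gamma$, and it lies in $Y_{q_0^2}(x)$ by (\ref{eq:trans}). So it equals $\Gamma$, and $\Gamma'\subseteq\Gamma$.

The point $y$ is generic over $k$, so a $k$-automorphism $\sigma$ of the universal domain takes $y$ to $x$. In particular $\dim_yY_{q_0}(y)=t$, so $\Gamma$ is the only component of $Y_{q_0}(y)$ through $y$. Applying $\sigma$, we get the uniqueness at $x$, and $\sigma\Gamma=\Gamma$.

Let $F_1\supseteq k$ be the field of definition of $\Gamma$. By uniqueness, it lies in the perfect closure of $K$. Since $\sigma$ fixes $F_1$, the point $x$ is generic in $\Gamma$ over $F_1$. So $F=K\cap F_1$ has the stated properties. It is stable under automorphisms because the closure of $\Gamma$ in $Y$ does not depend on $z$.

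Finally, an element of $V$ restricts to a polynomial of degree at most $2Nm$ on the $\bG_m$-orbit of $x$. If $q_0>2Nm$, this orbit therefore lies in the closure of $\Gamma$, and $F$ consists of $\bG_m$-invariants.
\end{proof}

The extension $K/F$ may be inseparable. The next lemma bounds its inseparability together with $\Gamma$.

\begin{lemma}\label{lem:bdd}
There are $b$, $C$ and a power $Q$ of $p$, independent of $i$, with the following properties.
\begin{enumerate}
\item Some $g_1,\dots,g_b\in V$ restrict to a basis of $V_\Omega|_\Gamma$. In these coordinates $\Gamma$ has bounded degree. It is defined over $F^{1/Q}$.
\item The $g_l^Q$ are linearly independent over $F$, and every $g\in V$ satisfies $g^Q=\sum\lambda_l(g)g_l^Q$ with $\lambda_l(g)\in F$.
\item Let $W\subset F$ be the $k$-span of $1$ and all $\lambda_l(g)$. Then $s_WW\subseteq V_C$ for some $s_W\ne0$.
\end{enumerate}
\end{lemma}
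\begin{proof}
In the open set $c\ne0$ of $\Spec\Sym V$, set the coordinate $1\in V$ equal to $1$, and impose the equations (\ref{eq:root}) for $q=p$ and all $g\in V$. These have degree at most $(N+1)p$. As in Lemma~\ref{lem:roots}(2), the resulting scheme $Y'$ is unramified over $\bA^N$. Its closed subscheme $Y^\circ$ is \'etale over $\bA^N$, hence open in $Y'$.

The subspace $V_K\cap\fm_x^{[q_0]}$ is the kernel of the $K$-linear map $V_K\to K^{q_0^N}$ that sends $g\in V$ to the vector $(g_a^{q_0})_a$. The entries of this vector lie in $V_{2Nq_0}$. Choose $g_1,\dots,g_{b'}\in V$ giving a basis modulo the kernel, so $b'\le q_0^N$. By Cramer's rule, every $g\in V$ satisfies
\begin{equation}\label{eq:cramer}
g\equiv\sum_l\frac{\Delta_l(g)}{\Delta}\,g_l\pmod{\fm_x^{[q_0]}},
\end{equation}
where the scalars $\Delta,\Delta_l(g)\in K$ lie in $V_j$ for a fixed $j$.

Substitute (\ref{eq:cramer}) into the equations of $Y'$. We obtain a scheme in $\bA^{b'}_K$, given by equations of bounded degree, in which $Y_{q_0}(x)$ is open and closed. These schemes are the specializations of one scheme of finite type over the fraction field $K'\subseteq\uK$ of $\bigcup_j\uV_j$. That scheme has a unique geometric component through the $K'$-point $x$. So this component is defined over $K'^{1/Q}$ for some $Q$, and it specializes to $\Gamma$. Hence $\Gamma$ has bounded degree, and $F_1^Q\subseteq K\cap F_1=F$. Renumbering the $g_l$ gives (1).

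Write $g|_\Gamma=\sum_{l\le b}\mu_l(g)g_l|_\Gamma$ with $\mu_l(g)\in F_1$. Evaluating at the generic point $x$ of $\Gamma$ gives (2), with $\lambda_l=\mu_l^Q$. The finitely many elements $\lambda_l(g_{l'})$, $l'\le b'$, lie in $K'$. Together with (\ref{eq:cramer}), this gives (3).
\end{proof}

\begin{definition}
The \emph{limit ring} of the sequence is $\cR=\bigcup_j\uF\uV_j\subseteq\uK$. Its fraction field $\cK$ is the \emph{limit field}.
\end{definition}

By Lemma~\ref{lem:bdd}, $V\subseteq\sum_lF^{1/Q}g_l$. So $\uF\uV$ is finite-dimensional over $\uF$, and $\uF[\uV]$ is a finitely generated domain of dimension $t$. Its specializations are $t$-dimensional domains mapping onto the rings $F[V]$, so they equal these rings. Using (\ref{eq:root}), we obtain:
\begin{enumerate}
\item each $\uF\uV_j$ is finite-dimensional, and $\cR[1/c]=\uF[\uV][1/c]$;
\item models of $\cK/\uF$ specialize to models of $K/F$;
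\item $[\cK:\cK^p]=p^t[\uF:\uF^p]=p^N$, so $z$ is a $p$-basis of $\cK$ and $\varphi(\cK)\subseteq\cK$;
\item for each $\uF$-algebra $\cO$ with fraction field $\cK$, there is $0\ne h_0\in\cO$ with
\begin{equation}\label{eq:h0}
h_0^j\uV_j\subseteq\cO\quad\text{for all integers }j\ge1.
\end{equation}
\end{enumerate}
Differential forms on $\cK$ are always absolute, not relative to $\uF$. So $\theta=dz/c$ is a top form on $\cK$, and $A(w)$ is defined for divisorial valuations of $\cK/\uF$.

Note that if $t=N$, then $F=k$ and $\dim V$ is bounded.

\section{Log canonical places of the limit}\label{sec:lc}

Valuations of $\cK$ will be real valued and trivial on $\uF$. Such a valuation is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field add up to $t$. Equivalently, its associated graded ring has transcendence degree $t$.

The following definition is suggested by (\ref{eq:CA}). See \cite{Can} for log discrepancies defined through $p^{-1}$-linear maps.

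\begin{definition}
An \emph{lc place} is a nontrivial valuation $w$ of $\cK$ such that
\begin{equation}\label{eq:lc}
w(\varphi f)\ge w(f)/p\quad\text{for all }f.
\end{equation}
If $m$ is bounded, we also require $w(\cR)\ge0$.
\end{definition}

Let connected linear algebraic groups $G_i$, possibly trivial, act on the $X_i$. Then $\hG=G\times\bG_m$ acts on $R$, and the ultraproduct $\uG$ of the groups $\hG(k)$ acts on $\uF$, $\cR$ and $\cK$. The two theorems of this section hold for every sequence $X_i$.

\begin{theorem}\label{thm:noAbh}
No lc place is Abhyankar.
\end{theorem}

\begin{theorem}\label{thm:exist}
If $t<N$, there is a $\uG$-invariant lc place. If $t=N$, then $m$ and $\dim V$ are bounded.
\end{theorem}

The first theorem is where the $\epsilon$-lc condition enters. As in the toric case \cite{Hen,BB}, the mechanism is Diophantine approximation.

\begin{lemma}\label{lem:transfer}
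Let $\delta>0$, and let $w$ be a divisorial valuation of $\cK$ with $A(w)\le0$ and $w(\uV_j)\ge-\delta j$ for all integers $j\ge1$. Then $m\le2\delta/\epsilon$.
\end{lemma}
\begin{proof}
Choose a regular affine model with a $p$-basis, one member of which cuts out the divisor of $w$. Specializing it, we get divisorial valuations of the fields $K$, again denoted by $w$. They have the same $A(w)$ and $w(c)$, and satisfy any given finite number of the inequalities $w(V_j)\ge-\delta j$.

Fix an integer $j$ with $\delta j\ge2N\delta+|w(c)|$, and then fix $i$. By (\ref{eq:root}) and Lemma~\ref{lem:roots}(1), for all $q$ and $g\in V_{jq}$,
$$w(g)\ge-q\big(|w(c)|+\delta N+\delta(j+N)\big)\ge-2\delta jq.$$
Apply this to $g^l$, where $g\in R_d$ and $l=\lfloor jqm/d\rfloor$, and let $q\to\infty$. We get $w(R_d)\ge-2\delta d/m$. Now use Lemma~\ref{lem:elc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noAbh}]
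Let $w$ be an Abhyankar lc place. By local uniformization of Abhyankar valuations over arbitrary fields \cite{Cut}, $w$ dominates a regular local ring $\cO$ of a model of $\cK$, with regular parameters $x_l$ whose values $\xi_l$ are linearly independent over $\bQ$. So $w$ is monomial in the $x_l$.

Let $y$ be a set of units lifting a $p$-basis of the residue field of $\cO$. Write $\theta=u\theta_0$ with $\theta_0=\dlog x\wedge\dlog y$. Since $\Car\theta_0=\theta_0$, we have $\varphi(1/u)=1/u$. So (\ref{eq:lc}) gives
\begin{equation}\label{eq:u}
w(u)\le0 .
\end{equation}

Let $0<\eta<1$. By Dirichlet's theorem, there are $\lambda\ge1$ and positive integers $\xi_l'$ with $|\xi_l'-\lambda\xi_l|\le\eta\xi_l$. The monomial valuation $w'$ with weights $\xi'_l$ is divisorial, and $(\lambda-\eta)w\le w'\le(\lambda+\eta)w$ on $\cO$. So for $f=f_1/f_2$ with $f_1,f_2\in\cO$,
$$w'(f)\ge(\lambda-\eta)w(f)-2\eta\,w(f_2).$$
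Take $f=1/u$. For small $\eta$, the integer $A(w')=w'(u)$ is less than $1$, hence at most $0$.

By (\ref{eq:h0}), $w'(\uV_j)\ge-jw'(h_0)$, so $m$ is bounded by Lemma~\ref{lem:transfer}. Therefore $w(\cR)\ge0$, and the displayed inequality improves this to $w'(\uV_j)\ge-2\eta\,w(h_0)j$. For small $\eta$, Lemma~\ref{lem:transfer} now gives $m<1$, a contradiction.
\end{proof}

To construct lc places, we first pass from filtrations to valuations. The argument combines the extension of $p^{-1}$-linear maps to a normalization, compare \cite[\S1.2]{BK}, with Berkovich's construction of multiplicative seminorms \cite[Ch.~1]{Ber}.

\begin{lemma}\label{lem:shilov}
Let $I\subseteq\cR$ be an ideal with $\varphi(I)\subseteq I$. Let $\nu:I\to\bR\cup\{\infty\}$ be invariant under multiplication by $\uF^\times$, with $\nu(0)=\infty$ and
$$\nu(f+g)\ge\min(\nu(f),\nu(g)),\quad\nu(fg)\ge\nu(f)+\nu(g),\quad\nu(\varphi f)\ge\nu(f)/p .$$
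Assume that $\bar\nu(f)=\lim_l\nu(f^l)/l$ is finite for $f\ne0$. Let $0\ne s\in I$ and $h=cs^{N+1}$. Then some valuation $w$ of $\cK$ satisfies (\ref{eq:lc}), $w\ge\nu$ on $I$, and $w(h)=\bar\nu(h)$.
\end{lemma}
\begin{proof}
The function $\bar\nu\ge\nu$ satisfies the first two inequalities. It is also homogeneous, i.e.\ $\bar\nu(f^l)=l\bar\nu(f)$. We claim that there is a constant $C$ such that, for all nonzero $f,g\in I$ and $l\ge0$,
\begin{equation}\label{eq:cond}
\nu(h_lg)\ge l\bar\nu(f)/p+\bar\nu(g)-C,\qquad\text{where }h_l=h\varphi(f)^l .
\end{equation}
For $l=0$, write $hg=\varphi^e(z^{q-1}cs^{(N+1)q}\cdot g^q)$. The first factor is a product of $(N+1)q$ elements of the finite set $\{s,sc,sz_1,\dots,sz_N\}\subset I$. So $\nu(hg)\ge\nu(g^q)/q-C$, and we let $q\to\infty$. For the inductive step, write
$$h_{l+1}g=\varphi\big(h_l\cdot(h_lg)^{p-1}fg\big).$$
Apply (\ref{eq:cond}) first with $(h_lg)^{p-1}fg$ in place of $g$, and then to each factor $h_lg$. This proves the claim.

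The ring $\cB=\cR[1/h]$ is a finitely generated $\uF$-algebra, stable under $\varphi$. For $f\in\cB$, put
$$\nu_h(f)=\lim_{l\to\infty}\big(\bar\nu(fh^l)-l\bar\nu(h)\big),$$
an increasing limit. The function $\nu_h$ is homogeneous and satisfies the first two inequalities. Also $\nu_h(1)=0$ and $\nu_h(h^{\pm1})=\pm\bar\nu(h)$. Taking $g=h$ and $l\to\infty$ in (\ref{eq:cond}) gives $\nu_h(\varphi f)\ge\bar\nu(f)/p$ for $f\in I$. Replacing $f$ by $fh^{pl}$, we see that $\nu_h$ satisfies the third inequality as well.

By Zorn's lemma, there is a maximal homogeneous function $w\ge\nu_h$ on $\cB$ that satisfies the three inequalities and $w(1)=0$. If $w(g)<\infty$, then $w_g(f)=\lim_l(w(fg^l)-lw(g))$ is another such function, and $w_g\ge w$. So $w_g=w$, whence $w(fg)=w(f)+w(g)$.

The proper ideal $\fa=\{w=\infty\}$ is stable under $\varphi$. By (\ref{eq:root}), $\fa\subseteq\fa^{[p]}$. Since $\cB$ is a noetherian domain, $\fa=0$. So $w$ extends to a valuation of $\cK$ with the required properties.
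\end{proof}

Now assume that $r=N-t$ is positive. We build the filtration from the directions transversal to $\Gamma$.

Let $\cO_\Gamma$ be the local ring of $Y_\Omega$ at the generic point of $\Gamma$, with maximal ideal $\fm$. It contains $K$. Let $(\cO_F,\fn)$ be the localization of $F\otimes_k\Omega$ at the kernel of its multiplication map to $\Omega$. It is regular of dimension $r$. The ring $\cO_\Gamma$ is flat over $\cO_F$, and $\cO_\Gamma/\fn\cO_\Gamma$ is the total ring of fractions of $K\otimes_F\Omega$. Hence, if $g_l\in K$ are linearly independent over $F$ and $f_l\in\cO_F$, then
\begin{equation}\label{eq:flat}
\sum f_lg_l\in\fn^\lambda\cO_\Gamma\quad\Longleftrightarrow\quad\text{all }f_l\in\fn^\lambda .
\end{equation}
Since $\fn$ has $r$ generators,
\begin{equation}\label{eq:skoda}
\varphi^e(\fn^\lambda\cO_\Gamma)\subseteq\fn^{\lfloor\lambda/q\rfloor-r}\cO_\Gamma ,
\end{equation}
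where nonpositive powers mean the unit ideal.

Let $M=M_i$ be the largest integer such that $V_\Omega\cap\fn^M\cO_\Gamma$ generates an ideal containing a power of $\fm$. \emph{The sequence $M$ is unbounded.} Indeed, $\fm^{[Q]}\subseteq\fn\cO_\Gamma$ because $\Gamma$ is defined over $F^{1/Q}$. So for every $q$, Lemma~\ref{lem:roots} gives
$$V_\Omega\cap\fm_x^{[q_0Qq]}\subseteq\fm^{[Qq]}\subseteq\fn^q\cO_\Gamma .$$
The left side generates an $\fm$-primary ideal, since $\Gamma$ is a component of $Y_{q_0Qq}(x)$.

\begin{definition}
Let $j\ge0$ be real, and $\lambda=(\lambda_i)$ a sequence of nonnegative integers. Let $\cN(j,\lambda)$ be the set of $s\in\uK$ such that, for each fixed integer $\beta$,
$$s\,\fn^\lambda\subseteq(V_j)_\Omega+\fn^{\lambda+\beta}\cO_\Gamma\quad\text{for almost all }i.$$
\end{definition}

\begin{lemma}\label{lem:room}
\begin{enumerate}
\item $\cN(j,\lambda)$ is a $\uG$-stable $\uF$-subspace of $\uF\uV_j$.
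\item We have $\uV_{j'}\cN(j,\lambda)\subseteq\cN(j+j',\lambda)$, and
$$\cN(j,\lambda)\cN(j',\lambda')\subseteq\cN(j+j',\lambda+\lambda'),\qquad\varphi\,\cN(j,\lambda)\subseteq\cN(j/p,\lceil\lambda/p\rceil).$$
\item If $\cN(j,\lambda)\ne0$ and $q\ge j$, then $\lambda\le q(M+r+1)$.
\item There are $j_0$ and $s_0\ne0$ with $s_0\in\cN(j_0,\lambda)$ for all $\lambda\le M/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Nonzero elements of $F$ are units of $\cO_F$, so $\cN(j,\lambda)$ is an $\uF$-subspace. It lies in $\uF\uV_j$ by (\ref{eq:flat}). Extend the action of $\gamma\in\hG(k)$ from $K$ to $\Omega$. Then $\gamma\otimes\gamma$ preserves $(V_j)_\Omega$, $\fn$ and $\cO_\Gamma$, which proves stability.

(2) The first two inclusions follow from the definition. Let $s\in\cN(j,\lambda)$ and $f\in\fn^{\lceil\lambda/p\rceil}$. Then $f\varphi(s)=\varphi(f^ps)$ with $f^p\in\fn^\lambda$. So the last inclusion follows from (\ref{eq:skoda}), since $\beta$ is arbitrary.

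(3) A nonzero $s$ is a unit of $\cO_\Gamma$. By Nakayama's lemma, $(V_j)_\Omega\cap\fn^\lambda\cO_\Gamma$ generates $\fn^\lambda\cO_\Gamma$. The $q$-roots of its elements generate an ideal containing $\fn^\lambda\cO_\Gamma$, and they lie in $V_\Omega\cap\fn^{\lfloor\lambda/q\rfloor-r}\cO_\Gamma$. So $\lfloor\lambda/q\rfloor-r\le M$.

(4) For $g\in V_\Omega\cap\fn^M\cO_\Gamma$, Lemma~\ref{lem:bdd} gives $g^Q=\sum f_lg_l^Q$ with $f_l\in W_\Omega$. By (\ref{eq:flat}), $f_l\in\fn^M$. By the choice of $M$, the space $W_\Omega\cap\fn^M$ therefore generates an $\fn$-primary ideal $\fa\subset\cO_F$.

Choose a finite-dimensional $k$-subspace $W'\subset F$ such that $W'_\Omega$ maps onto $\cO_F/\fa$, and $s'\ne0$ with $s'W'\subset R$. Choose $q$, now depending on $i$, with $s'W'\subseteq V_q$. The quotient $\cO_F/\fa^q$ is spanned by products of an element of $W'_\Omega$ with at most $q$ elements of $W_\Omega$. Since $1\in W$, this gives
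$$s's_W^q\,\cO_F\subseteq(V_{(C+1)q})_\Omega+\fn^{Mq}\cO_\Gamma .$$
Let $s_0$ be a nonzero $q$-root of $s's_W^q$. For $f\in\cO_F$, the element $fs_0$ is a $q$-root of $s's_W^qf^q$. Hence
$$s_0\cO_F\subseteq(V_{C+1+N})_\Omega+\fn^{M-r}\cO_\Gamma .$$
Since $M$ is unbounded, this proves (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $t=N$. Then $\uF=\uk$ and $\dim V$ is bounded. Suppose that $m$ is unbounded. Give a homogeneous element of $\cR$ of degree $d=(d_i)$ the weight $\lim d/m$. This is a real grading of $\cR$, and it is nontrivial because $R_m\ne0$. The lowest weight defines a valuation with graded ring $\cR$, hence an Abhyankar valuation. It satisfies (\ref{eq:lc}), since $\varphi(R_d)\subseteq R_{(d+1)/p-1}$. This contradicts Theorem~\ref{thm:noAbh}.

Now let $t<N$. First note that $t>0$. Otherwise $\cO_F=\cO_\Gamma$ is the local ring at $x$. By Lemma~\ref{lem:room}(2),(4), $\cN(1/2,0)\ne0$, so $V_{1/2}$ generates the $1$-jets at $x$. Then $V_{1/2}$ contains a $p$-basis, contrary to the definition of $m$.

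\emph{Suppose that $m$ is unbounded.} Put
$$I=\bigcup_j\cN(j,0),\qquad\nu(f)=-\inf\{j\mid f\in\cN(j,0)\}\quad(f\ne0).$$
By Lemma~\ref{lem:room}, these satisfy the assumptions of Lemma~\ref{lem:shilov}. Since $t>0$, we can choose $s\in I$ so that $h=cs^{N+1}$ is transcendental over $\uF$. Then $h$ has a pole along some divisorial valuation. By (\ref{eq:h0}), $h^l\in\uF\uV_j$ forces $l\le C(j+1)$ for a constant $C$. So $\bar\nu(h)<0$, and we obtain an lc place $w$ with $w(h)<0$.

\emph{Suppose that $m$ is bounded.} Let $I$ be the sum of all $\cN(j,\lambda)$. Let $\nu(f)$ be the supremum of the $\rho$ such that $f$ lies in the sum of the $\cN(j,\lambda)$ with $\lim\lambda/M\ge\rho$. Then $\nu\ge0$ is $\uG$-invariant and satisfies the three inequalities of Lemma~\ref{lem:shilov}.

Here $F\subseteq k(X)$, so $\cR$ is graded. Apply (\ref{eq:flat}) to a homogeneous $F$-basis of $FV_j$. It shows that the degree $d$ component of an element of $\cN(j,\lambda)$ lies in $\cN(d/m,\lambda)$. By Lemma~\ref{lem:room}(3), $\nu(f)$ is bounded by a linear function of $\deg f$ for $f\ne0$. So $\bar\nu(f)$ is finite.

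Take $s=s_0$ in Lemma~\ref{lem:shilov}. Then $w(h)\ge\nu(h)>0$. For $f\in\cR$ we have $w(hf^l)\ge0$ for all $l$, so $w(f)\ge0$. Thus $w$ is an lc place.

\emph{It remains to make $w$ invariant.} For $f\in\cR$ put $\bar w(f)=\min_{\gamma\in\uG}w(\gamma f)$. The elements $\gamma f$ lie in one finite-dimensional space $\uF\uV_j$, on which $w$ defines a finite flag. The condition that $\gamma f$ lies in a member of this flag is an ultraproduct of Zariski closed conditions on $\hG_i$. So the minimum is attained on an ultraproduct of dense open sets.

Consequently, on any finite subset of $\cR$ we have $\bar w=w\circ\gamma$ for a single $\gamma$. Since $\gamma$ commutes with $\varphi$ up to a scalar, $\bar w$ is an invariant valuation satisfying (\ref{eq:lc}). In the first case $\bar w(h)\le w(h)<0$. In the second case $\bar w(h)\ge\nu(h)>0$ and $\bar w(\cR)\ge0$. So $\bar w$ is an lc place.
\end{proof}

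\section{Boundedness of Fanos of complexity at most one}

\begin{notation}
Let $G$ be a connected reductive group, $B$ a Borel subgroup, and $U$ the unipotent radical of $B$. The \emph{complexity} of a $G$-variety is the least codimension of a $B$-orbit. Normal varieties of complexity zero are the spherical ones. We make no assumption on the stabilizer group schemes. All subgroups below are taken with their reduced structure.
\end{notation}

In the following theorem the group is not fixed.

\begin{theorem}\label{thm:main}
For any $p$, $n$ and $\epsilon$, the $n$-dimensional $\epsilon$-lc Fano varieties that admit an action of a connected reductive group with complexity at most one form a bounded family.
\end{theorem}

We will use three known results, all valid in characteristic $p$.
\begin{enumerate}
\item[(G1)] \emph{The local structure theorem} \cite[\S\S1--2]{Kno93a}. Let $S$ be a finitely generated domain with a rational $G$-action, and $P=LP_u$ the common stabilizer of the $B$-stable lines in $S$. Then $P_u$ acts on $\Spec S$ with finite general stabilizers, and its general orbits are $[L,L]$-stable. In particular,
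$$\trdeg S=\trdeg S^U+\dim G/P .$$
Also, at a general point $y$ the group $P_y^0$ is reductive with Borel subgroup $B_y^0$, since it maps to $L$ with finite kernel and with image containing $[L,L]$.
\item[(G2)] \emph{Knop's finiteness theorem} \cite{Kno93b}. The ring of regular functions on a normal unirational $G$-variety of complexity at most one is finitely generated.
\item[(G3)] \emph{Seitz's theorem} \cite{Sei}. Let $H$ be a simply connected simple group over an algebraically closed field $\Omega$ of characteristic $p$. Every abstract homomorphism $H(\Omega)\to\GL_b(\Omega)$ is the composite of a diagonal map to $H\times\dots\times H$, twisted by field embeddings, and a morphism of algebraic groups. In particular, the Zariski closure of its image is connected and semisimple.
\end{enumerate}

\begin{lemma}\label{lem:group}
Let $H_i\subseteq\GL_b(\Omega_i)$ be connected reductive groups over algebraically closed fields of characteristic $p$. Suppose that they act with complexity at most one on the specializations of a closed subvariety $Z\subseteq\bA^b_{\uO}$. Then the Zariski closure $\cH$ of their ultraproduct is connected and reductive, and acts on $Z$ with complexity at most one.
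\end{lemma}
\begin{proof}
Almost all $H_i$ have the same root system. The closure of the ultraproduct of the connected centers is a torus. By (G3), the ultraproduct of each simple factor has connected semisimple closure. These closures commute and generate $\cH$, which is therefore connected and reductive.

The closure of an ultraproduct of Borel subgroups $B_i$ is solvable. Its orbit closure through a point $(y_i)$ specializes to closed sets containing the orbits $B_iy_i$. So it has an orbit of codimension at most one.
\end{proof}

From now on in this section, the $G_i$ are reductive and the $X_i$ have complexity at most one. Then $Y$ has complexity at most one under $\hG$.

\begin{lemma}\label{lem:Abh}
Every $\uG$-invariant valuation $w$ of $\cK$ is Abhyankar.
\end{lemma}
\begin{proof}
The Chow point $\zeta$ of $\Gamma$ is the generic point of a projective variety of dimension $r=N-t$ with a linear $\hG$-action. Apply (G1) to the cone over this variety. It shows that the stabilizer of $\zeta$ contains a connected reductive group $H$ with Borel subgroup $B_\zeta^0$, where $B\subseteq\hG$. Moreover,
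$$\dim B_\zeta x=\dim Bx-\dim B\zeta\ge(N-1)-r=t-1 .$$
So $H$ acts linearly on $V_\Omega|_\Gamma$, and with complexity at most one on the closure of $\Gamma$. By Lemmas~\ref{lem:bdd} and~\ref{lem:group}, a connected reductive group $\cH$ over $\uO$ acts with complexity at most one on the domain $S=(\uF[\uV]\otimes_{\uF}\uO)_{\rm red}$.

The subspaces $\{w\ge\rho\}\cap\uF\uV^j$ are ultraproducts of $\hG$-stable $F$-subspaces of $K$. These are generic fibers of equivariant vector bundles over a model of $F$, so their restrictions to $\Gamma$ span $H$-stable spaces. Hence the $\uO$-span of $\{w\ge\rho\}\cap\uF[\uV]$ in $S$ is $\cH$-stable.

Extend $w$ to a valuation $w_1$ of $S$ which is trivial on $\uO$, and put $w_2(f)=\min_{\gamma\in\cH}w_1(\gamma f)$. This is an $\cH$-invariant valuation. By the previous paragraph, it still extends $w$. The deficit in Abhyankar's inequality cannot decrease in such an extension, so it suffices to show that $w_2$ is Abhyankar.

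Now let $B$ and $U$ refer to $\cH$. The algebra $S^U$ is graded by weights, and $w_2$ respects this grading. The field of $B$-invariant rational functions has transcendence degree at most one, so every valuation of it is Abhyankar. Hence $\trdeg\gr(S^U)=\trdeg S^U$.

The domain $\gr S$ carries a rational $\cH$-action. Its $U$-invariants contain $\gr(S^U)$, which has the same weights as $S^U$. Apply (G1) to $S$ and to a large finitely generated $\cH$-subalgebra of $\gr S$. We get $\trdeg\gr S\ge\trdeg S$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that, for any sequence $X_i$ in our class, the rings $R$ have a bounded number of generators and relations, of bounded degrees.

\emph{Step 1: numerical bounds.} By Lemma~\ref{lem:Abh} and Theorem~\ref{thm:noAbh}, there is no invariant lc place. By Theorem~\ref{thm:exist}, $t=N$, and $m$ and $\dim V$ are bounded. This holds for every sequence, so by Lemma~\ref{lem:roots}(4) the degree $(-K_X)^n$ is bounded on our whole class.

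Now $\uF=\uk$, and $\cR$ is the direct sum of the ultraproducts of the $R_d$. By Lemma~\ref{lem:group}, the closure $\cH$ of $\uG$ in $\GL(\uV)$ is connected and reductive, and acts on $\Spec\uk[\uV]$ with complexity at most one.

\emph{Step 2: boundary divisors.} Let $Y_1=\hG\cdot Y^\circ$. By Lemma~\ref{lem:roots}(2), it is an open subset both of $Y$ and of $\Spec k[V]$. It is the specialization of an $\cH$-stable open set $\mathcal Y_1\subseteq\Spec\uk[\uV]$. Call a prime divisor $D\subset Y\setminus Y_1$ a \emph{boundary divisor}. It is $\hG$-stable, with $A(\ord_D)=1$ and $\ord_Dc\ge1$.

The numbers $\ord_Dc$ are bounded. Otherwise, choose $D_i$ for which they are unbounded, and put $w(f)=\lim\ord_{D}f/\ord_{D}c$ for $f\in\cR[1/c]$. By (\ref{eq:CA}), $w$ satisfies (\ref{eq:lc}). The ideal $\{w=\infty\}$ is $\varphi$-stable, hence zero as in Lemma~\ref{lem:shilov}. So $w$ is an invariant lc place, which is impossible.

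Let $\uD^1,\uD^2,\dots$ be sequences $\uD^l=(D_i^l)$ of boundary divisors. For $f\in\cR[1/c]$ put
$$w(f)=\lim_l\lim_i\ord_{D_i^l}f\in\bZ\cup\{\infty\},$$
using a nonprincipal ultrafilter in $l$. Then $1\le w(c)<\infty$ and $w(\varphi f)\ge w(f)/p-1$. Again $\{w=\infty\}=0$, so $w$ is an invariant discrete valuation with $w(\cR)\ge0$. By Lemma~\ref{lem:Abh} it is divisorial, say $w=b\ord_E$. It is not an lc place, so $A(w)\ge1$ by (\ref{eq:CA}).

Choose a smooth affine model $Z$ of $\cK$ on which $E$ is a smooth divisor with equation $y$, and on which $\theta$ has no zeroes or poles outside $E$. For almost all $l$, the order along $\uD^l$ agrees with $w$ on $y$ and on a finite set of generators of $\uk[Z]$. For such $l$ and almost all $i$, the divisor $D_i^l$ is therefore centered on $E_i\subset Z_i$, and
$$1=A(\ord_{D_i^l})=A(w)+\big(\text{log discrepancy of $D_i^l$ for }(Z_i,E_i)\big).$$
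The last term is positive unless $D_i^l=E_i$. So $\uD^l$ is the specialization of $E$ for almost all $l$.

If all $\uD^l$ are equal, this shows that every sequence of boundary divisors is the specialization of an invariant divisorial valuation of $\cK$. It also shows that the $\uD^l$ cannot be pairwise distinct in the ultraproduct. So the boundary divisors of almost all $Y$ are the specializations of a single finite list $E_1,\dots,E_s$.

\emph{Step 3: finite generation.} The $E_l$ are $\uG$-invariant, hence $\cH$-invariant, and they have no center on $\mathcal Y_1$. Extract them by an equivariant normalized blowup of $\Spec\uk[\uV]$ with center outside $\mathcal Y_1$. Then remove all other divisors outside $\mathcal Y_1$. We obtain a normal $\cH$-variety of complexity at most one. Since the rings $R$ are normal, its ring of regular functions is $\cR$.

We claim that this variety is rational. The field $\cK$ is purely transcendental over the invariants of a Borel subgroup of $\cH$. So if the claim fails, $\cK$ contains the function field of a curve of positive genus, and so do almost all $K$. Fix such an $i$. The orbits of $\hG$ are unirational, so this function field lies in $k(X)^G$. Its algebraic closure in $k(X)$ is again the function field of a curve of positive genus, which has connected \'etale covers of arbitrarily large degree.

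Normalize $X$ in the corresponding extensions of $k(X)$. These are unramified at every divisorial valuation. So we obtain $\epsilon$-lc Fano $G$-varieties of complexity at most one and of unbounded degree. This contradicts Step 1, and proves the claim.

By (G2), $\cR$ is finitely generated. It is normal, and the prime divisors of $\Spec\cR$ outside $\mathcal Y_1$ are among the $E_l$. So $\cR$ specializes to normal graded subrings $R'\subseteq R$ with fraction field $K$, such that every prime divisor of $\Spec R'$ is a prime divisor of $Y$. Hence $R\subseteq R'$. Thus the rings $R=R'$ have presentations of bounded size, and the varieties $X=\Proj R$ are bounded.
\end{proof}

\section{Birational boundedness of Fano threefolds}\label{sec:three}

In dimension three, lc places can be excluded without a group.

\begin{theorem}\label{thm:three}
Conjecture~\ref{conj:weak} holds for $n=3$ in every characteristic. In particular, $\epsilon$-lc Fano threefolds are birationally bounded.
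\end{theorem}
\begin{proof}
Take any sequence $X_i$, with trivial groups $G_i$. By Lemma~\ref{lem:roots}(4) and Theorem~\ref{thm:exist}, it suffices to exclude the case where $t\le3$ and there is a $\bG_m$-invariant lc place $w$.

\emph{Suppose that $m$ is unbounded.} By \cite{CP}, $\cK$ has a regular projective model on which the divisor of $\theta$ has simple normal crossings. At the center of $w$, write $\theta=u\,\dlog x\wedge\dlog y$, where $u$ is a unit times a Laurent monomial $\prod x_l^{a_l}$ in regular parameters. As in (\ref{eq:u}), $w(u)\le0$, so some $a_l\le0$. The divisor $x_l=0$ has $A\le0$. By (\ref{eq:h0}) and Lemma~\ref{lem:transfer}, $m$ is bounded, a contradiction.

\emph{Suppose that $m$ is bounded.} Then $\cR=\bigoplus\cR_d$ is graded. After changing $\omega$ and $\tau$, we have $\cK=\cK_0(\tau)$ and $\theta=\omega\wedge d\tau$, where $\cK_0$ is the subfield of degree zero and $\omega$ is a top form on it. By invariance and Theorem~\ref{thm:noAbh}, the restriction $v$ of $w$ to $\cK_0$ is not Abhyankar. So $\cK_0$ is the function field of a surface over $\uF$, and $v$ has rational rank one and algebraic residue field. The argument below is modeled on the surface case of \cite{JM}.

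Let $S_0$ be a regular projective model of $\cK_0$. Let $S_l\to S_{l-1}$ be the blowup of the center of $v$, with exceptional curve $E_l$. Fix $d_0>0$ with $\cR_{d_0}\ne0$. For $d$ divisible by $d_0$, put
$$D_{d,l}=-\frac1d\sum_{E\subset S_l}\ord_E(\cR_d/\tau^d)\,E .$$
This divisor is nef, since $dD_{d,l}$ moves without fixed components. The divisors $D_{d,0}$ are bounded above by a fixed divisor, by (\ref{eq:h0}), and below by $D_{d_0,0}$. So they are supported on a fixed curve $\Delta$, which we enlarge to contain the divisor of $\omega$ and the center of $v$.

Write $D_{d,l}$ as the pullback of $D_{d,l-1}$ minus $\mu_{d,l}E_l$. Since $D_{d,l}^2\ge0$, we have $\sum_l\mu_{d,l}^2\le D_{d,0}^2\le C$, with $C$ independent of $d$.

For large $l$, the total transform of $\Delta$ has simple normal crossings at the center of $v$. If the center were a crossing point for all large $l$, then $v$ would have rational rank two. So for infinitely many $l$, the only component through the center is $E_l$. Take more than $C$ such indices. For one of them, $\mu_{d,l}\le1$ for infinitely many factorials $d$. Fix this $l$ and put $E=E_l$.

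Let $x_1,x_2$ be regular parameters at the center, with $E=\{x_1=0\}$. Let $\omega_0$ generate the top forms there. Then $\theta=u\,\omega_0\wedge\dlog\tau$, where $u$ is a unit times $x_1^{a-1}\tau$ and $a=1+\ord_E\omega$.

For $d$ as above, choose $f\tau^d\in\cR_d$ with least order $\ord_Ef=de_d$, and write $f=x_1^{de_d}\tilde f$. Then $\tilde f$ is regular at the center, and $\tilde f|_E$ vanishes there to order at most $d\mu_{d,l}\le d$. Hence
$$g=x_1^{q-1}\tilde f^{\lfloor(q-1)/d\rfloor}\notin(x_1^q,x_2^q).$$
So $\Car^e(g'g\,\omega_0)=\omega_0$ for some $g'$ regular at the center, that is, $\varphi^e(g'g/u)=1/u$. By (\ref{eq:lc}), $(q-1)w(u)+v(g)\le0$. Letting $q\to\infty$, and using $w(f\tau^d)\ge0$, we get
$$a\,v(x_1)+w(\tau)+v(\tilde f)/d\ \le\ 0\ \le\ e_d\,v(x_1)+w(\tau)+v(\tilde f)/d .$$
Thus $a\le e_d$. Every positive integer divides one of our factorials, so $\ord_E(\cR_d/\tau^d)\ge ad$ for all $d$.

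Let $w'$ be the Gauss extension of $\ord_E$ to $\cK$ with $w'(\tau)=-a$. It is divisorial, $A(w')=0$ and $w'(\cR)\ge0$. This contradicts Lemma~\ref{lem:transfer}.
\end{proof}

\begin{remark}\label{rem:left}
The first case of this proof uses only resolution. So embedded resolution in dimension at most $n$, over fields of finite $p$-degree, implies the birationality statement of Conjecture~\ref{conj:weak} in dimension $n$.

By Theorems~\ref{thm:noAbh} and~\ref{thm:exist}, all of Conjecture~\ref{conj:weak} would follow if every limit field with an lc place had an Abhyankar one. This is a characteristic $p$ analogue of a conjecture of Jonsson and Musta\c t\u a \cite{JM}, whose version for log canonical thresholds was proved by Xu \cite{Xu} in characteristic zero. For Conjecture~\ref{conj:BAB}, one would further need to carry out Steps 2 and 3 in the proof of Theorem~\ref{thm:main} without a group, and in particular to replace (G2). Our bounds are not effective, and they may depend on $p$.
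\end{remark}

\end{document}
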